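# Lebesgue, Wasserstein and Gromov–Wasserstein spaces up to bi-Lipschitz equivalence: curvature and sharp snowflake exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bauer, Mémoli, Needham and Nishino classified the Alexandrov curvature bounds of the Lebesgue, Gromov–Wasserstein (GW) and Wasserstein spaces over a geodesic space Z. We prove a version of this classification for arbitrary open subsets and arbitrary bi-Lipschitz changes of metric, with one case left open. We also determine the finite subsets of GW space, up to scale and arbitrarily small distortion. For Z = ℝᵈ with d ≥ 3, and p > 1, we show that the sharp exponent of snowflake universality is max{1/p, 1/2} for GW space and 1/p for Wasserstein space. For p > 2 the latter disproves a conjecture of Andoni, Naor and Neiman.

## 1. Introduction

Throughout, $1\le p<\infty$, and $Z$ is a Polish geodesic space with at least two points. We consider three spaces:

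- $\mathcal L_p(Z)$, the space of $p$-integrable maps $[0,1]^2\to Z$;
- $\mathcal P_p(Z)$, the Wasserstein space, with metric $W_p$;
- $\mathcal M_p(Z)$, the space of networks $(X,\omega_X,\mu_X)$ modulo distance zero. Here $(X,\mu_X)$ is a Polish probability space, $\omega_X:X^2\to Z$ is $p$-integrable, and
$$\mathrm{GW}(X,Y)^p=\inf_{\pi\in\Pi(\mu_X,\mu_Y)}\iint d\big(\omega_X(x,x'),\omega_Y(y,y')\big)^p\,d\pi(x,y)\,d\pi(x',y').$$

We omit the customary factor $1/2$ in GW. CBB($K$) and CAT($K$) spaces are complete length spaces with curvature at least $K$ and at most $K$, as in [AKP].

A map $f$ has *distortion at most $D$* if $a\,d(x,y)\le d(fx,fy)\le Da\,d(x,y)$ for some $a>0$ and all $x,y$. We write $c_Y(X)$ for the infimal distortion of a map $X\to Y$. An injection $f$ is *quasisymmetric* if $d(fx,fy)/d(fx,fz)\le\eta(d(x,y)/d(x,z))$ for an increasing $\eta$ with $\eta(0+)=0$. Finally, $Z_p^N$ is $Z^N$ with the $\ell_p$ product metric.

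A space has *finite Nagata dimension* if there are $M,c$ such that, for every $R>0$, it has a cover by sets of diameter at most $cR$ in which every set of diameter at most $R$ meets at most $M$ members. Doubling spaces and trees are examples [LS].

### Previously known results

Bauer, Mémoli, Needham and Nishino [BMNN, Theorem 1] construct submetries
$$\mathcal L_p(Z)\xrightarrow{Q}\mathcal M_p(Z)\xrightarrow{E}\mathcal P_p(Z)$$
and an isometric section of $E$. Their curvature theorem [BMNN, Theorem 3] says the following.

- For $p\ne2$, none of the three spaces is CBB($K$) or CAT($K$).
- For $p=2$, each has a lower curvature bound exactly when $Z$ is CBB(0).
- $\mathcal L_2(Z)$ has an upper bound exactly when $Z$ is CAT(0), and $\mathcal P_2(Z)$ exactly when $Z$ is an interval. The space $\mathcal M_2(Z)$ never has one.

Andoni, Naor and Neiman [ANN] proved that $c_{\mathcal P_p(\mathbb R^3)}(F,d^{1/p})=1$ for every finite metric space $(F,d)$ and every $p>1$. They showed that the exponent $1/p$ is sharp for $p\le2$. For $p>2$ they conjectured, after their Theorem 2, that $c_{\mathcal P_p(\mathbb R^3)}(F,\sqrt d)$ is bounded in terms of $p$ alone. To my knowledge, the best lower bound for $p>2$ is Zolotov's [Z1]: for $\alpha>1/2$, some $n$-point spaces $(F,d^\alpha)$ require distortion $\gtrsim(\log n)^{\alpha-1/2}$.

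### New results

**Theorem A (curvature).** *Let $\mathcal X$ be one of the three spaces, and let $U\subset\mathcal X$ be nonempty and open.*

1. *If $p\neq2$, then $U$ has no bi-Lipschitz embedding into any CBB($K$) or CAT($K$) space.*
2. *If $p=2$, then $U$ embeds bi-Lipschitzly into a CBB($K$) space for some $K$ if and only if $Z$ embeds bi-Lipschitzly into a CBB(0) space. In that case all of $\mathcal X$ embeds bi-Lipschitzly into a CBB(0) space.*
3. *For $\mathcal X=\mathcal L_2(Z)$, statement 2 also holds with CAT in place of CBB.*
4. *For $\mathcal X=\mathcal M_p(Z)$ and every $p$, the set $U$ has no quasisymmetric embedding into any CAT($K$) space.*

In the next three theorems, $U$ is any nonempty open subset of $\mathcal M_p(Z)$.

**Theorem B (finite subsets of GW space).** *For every finite metric space $F$,*
$$c_U(F)=c_{\mathcal P_p(\mathcal L_p(Z))}(F)=\inf_{N,\;G\le S_N}c_{Z_p^N/G}(F),$$
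*where $G$ acts by permuting coordinates.*

Fix a family of expanders $(V_n,d_n)$. These are $n$-vertex regular graphs of a fixed degree, with their path metrics, whose nontrivial random-walk eigenvalues lie in $[-\lambda,\lambda]$ for a fixed $\lambda<1$. Implicit constants below do not depend on $n$.

**Theorem C (sharp snowflake exponents).** *Put $\theta=\max\{1/p,1/2\}$.*

1. *$c_U(F,d^\theta)=1$ for every finite metric space $(F,d)$.*
2. *If $Z$ embeds bi-Lipschitzly into $L_p$, then $c_U(V_n,d_n^\alpha)\asymp(\log n)^{\alpha-\theta}$ for $\theta\le\alpha\le1$.*
3. *If $Y$ is Polish and has finite Nagata dimension, then*
$$c_{\mathcal P_p(Y)}(V_n,d_n^\alpha)\gtrsim(\log n)^{\alpha-1/p}\qquad(1/p\le\alpha\le1).$$
*This bound is sharp if $p>1$ and $Y$ contains a bi-Lipschitz copy of $[0,1]^3$.*

Part 3 with $Y=\mathbb R^3$ and $\alpha=1/2$ **disproves the conjecture of [ANN] for every $p>2$.**

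**Theorem D (GW space does not embed into its neighbours in the chain).**

1. *If $Y$ is Polish of finite Nagata dimension and $1<p'<\infty$, there are finite sets $F_n\subset U$ with $c_{\mathcal P_{p'}(Y)}(F_n)\to\infty$.*
2. *If $Z$ embeds bi-Lipschitzly into $L_p$, then $U$ does not embed bi-Lipschitzly into $\mathcal L_p(Z)$. In particular, $Q$ has no Lipschitz section over $U$.*

The main new tools are an exact embedding into GW space (Lemma 1) and a Poincaré inequality for Wasserstein spaces (Proposition 5). Parts 1–3 of Theorem A are softer and follow from local embeddings by standard blow-up arguments. I do not determine for which $Z$ the space $\mathcal P_2(Z)$ embeds bi-Lipschitzly into a CAT($K$) space. This is the one case of [BMNN, Theorem 3] without a counterpart in Theorem A.

## 2. Finite subsets of GW space

Maps that are constant on the squares of some $n\times n$ grid are dense in $\mathcal L_p(Z)$. We call them step maps. Since $Q$ is 1-Lipschitz and onto, finite networks with uniform measure are dense in $\mathcal M_p(Z)$. Write $u_A$ for the uniform measure on a finite set $A$, and $[N]=\{1,\dots,N\}$.

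**Lemma 1.** *Let $U\subset\mathcal M_p(Z)$ be nonempty and open, and let $S\subset Z_p^N$ be closed and bounded. For all small $\tau>0$ there is a map $\mathcal P_p(S)\to U$ that multiplies all distances by $(\tau^2/N)^{1/p}$.*

*Proof.* Choose a finite network $(A,w,u_A)\in U$, and put $\Theta=A\sqcup[N]\sqcup\{*\}$. Since $Z$ has no isolated points, after a small perturbation we may extend $w$ to an injective map $\Theta^2\to Z$. Let $\eta>0$ be the least distance between two of its values.

Let $\Omega=A\sqcup[N]\sqcup S$, and let $t:\Omega\to\Theta$ collapse $S$ to $*$. Define a kernel on $\Omega$ by
$$\omega(s,i)=s_i\quad(s\in S,\ i\in[N]),\qquad \omega(x,x')=w(tx,tx')\quad\text{otherwise}.$$
For $\mu\in\mathcal P_p(S)$ put
$$X_\mu=\big(\Omega,\ \omega,\ (1-2\tau)u_A+\tau u_{[N]}+\tau\mu\big).$$
The kernel is bounded, so $X_\mu\to(A,w,u_A)$ uniformly in $\mu$ as $\tau\to0$. Thus all $X_\mu$ lie in $U$ when $\tau$ is small.

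Put $W=W_p(\mu,\nu)$ and $\Delta=\operatorname{diam}S$. The coupling that is diagonal on $A\sqcup[N]$ and optimal on $S$ gives $\mathrm{GW}(X_\mu,X_\nu)^p\le\tau^2W^p/N$.

Conversely, let $\pi$ be any coupling, and let $\varepsilon=\pi\{(x,y):tx\ne ty\}$. We estimate its cost on two disjoint regions.

On the region $tx\ne ty$, $(x',y')\in A^2$, the integrand is at least $\eta^p$. For $\tau\le1/8$ we have $\pi(A^2)\ge1-4\tau\ge1/2$. So this region contributes at least $\varepsilon\eta^p/2$.

Now take the region $(x,y)\in S^2$, $x'=y'\in[N]$. Each point $(i,i)$ has $\pi$-mass at least $\tau/N-\varepsilon$. The restriction $\pi|_{S^2}$ can be completed to a coupling of $\tau\mu$ and $\tau\nu$ by adding mass at most $\varepsilon$. So this region contributes at least
$$(\tau/N-\varepsilon)_+\,(\tau W^p-\varepsilon\Delta^p)_+\ \ge\ \tau^2W^p/N-2\tau\varepsilon\Delta^p.$$
If $4\tau\Delta^p\le\eta^p$, the total cost is at least $\tau^2W^p/N$. ∎

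The next observation is standard. See [Z2] for the relation between finite Euclidean quotients and quadratic Wasserstein spaces.

**Lemma 2.** *If a finite group $G$ acts isometrically on a Polish space $X$, then $Gx\mapsto u_{Gx}$ embeds $X/G$ isometrically in $\mathcal P_p(X)$.*

*Proof.* Every coupling moves all mass by at least $d(Gx,Gy)$. If $d(x,y)=d(Gx,Gy)$, then the law of $(gx,gy)$, with $g$ uniform in $G$, attains this bound. ∎

**Proof of Theorem B.** Call the three quantities $a,b,c$, in order.

Finitely supported measures on step maps are dense in $\mathcal P_p(\mathcal L_p(Z))$. Any finitely many of them lie in a rescaled copy of $\mathcal P_p(S)$ for some finite $S\subset Z_p^N$. So Lemma 1 gives $a\le b$.

The space $\mathcal L_p(Z)$ contains a rescaled copy of $Z_p^N$, so Lemma 2 gives $b\le c$.

To prove $c\le a$, approximate a finite subset of $U$ by uniform networks on a common set $[n]$. Replace every node by $k$ copies. This gives points of $Z_p^{(nk)^2}/S_{nk}$, where $S_{nk}$ permutes rows and columns simultaneously. The distance between two of these points, multiplied by $(nk)^{-2/p}$, is exactly the GW infimum restricted to couplings with entries in $(nk)^{-1}\mathbb Z$. By Birkhoff's theorem these couplings become dense as $k\to\infty$. Hence the rescaled distances converge to the GW distances. ∎

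**Corollary 3.** *Every finite subset of $\mathcal P_p(L_p)$ or of $\mathcal P_p(\ell_2)$ embeds in $U$ with distortion arbitrarily close to 1.*

*Proof.* Since $Z$ contains a segment, $Z_p^N$ contains a rescaled copy of every finite subset of $\ell_p^N$. For $\mathcal P_p(L_p)$, approximate by finitely supported measures on step functions and apply Lemma 1. The space $\ell_2$ embeds isometrically in $L_p$ by Gaussian variables. ∎

**Proof of Theorem C(1).** We use a quotient of the Hamming cube by a linear code, a type of space studied in [KN]. Compare also Bourgain's theorem that $\mathcal P_1(\ell_1)$ is universal [Bo].

Replacing $d$ by $\lceil kd\rceil$ with $k$ large, we may assume that $d$ is integer valued. Then $F$ is isometric to a set of vertices of a finite connected graph, with edge set $\mathsf E$.

Give $\mathbb F_2^{\mathsf E}$ the metric $|x+y|^\theta$, where $|\cdot|$ is Hamming weight. This space is isometric to a subset of $\ell_p$ or of $\ell_2$. Let $\partial$ be the mod 2 boundary map, and let $G=\ker\partial$ act by translations. Fix a vertex $v_0$ and send each vertex $v$ to the orbit $\partial^{-1}(v+v_0)$.

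An edge set with boundary $u+v$ contains a path from $u$ to $v$, and such a path has boundary $u+v$. So the distance between the orbits of $u$ and $v$ is exactly $d(u,v)^\theta$. Apply Lemma 2 and Corollary 3. ∎

## 3. Proof of Theorem A

We use three known facts.

**(F1)** An ultralimit of pointed CBB($K_i$) spaces with $K_i\to0$ is CBB(0), and likewise for CAT. Both classes with $K=0$ are closed under finite $\ell_2$ products. CBB(0) is also closed under quotients by finite isometry groups [AKP, Chapters 8 and 9].

**(F2)** If $f$ is a Lipschitz map from a cube in $\mathbb R^N$ to a metric space, then at almost every $x$ there is a seminorm $\|\cdot\|_x$ with $t^{-1}d(f(x+tu),f(x+tv))\to\|u-v\|_x$ as $t\downarrow0$, for all $u,v$ [Ki].

**(F3)** The space $\ell_3$ has no quasisymmetric embedding into a CAT(0) space [EMN, §§1.2–1.3].

To pass from finite subsets to a whole space, we apply (F1) along an ultrafilter containing the tails of the directed set of pairs (finite subset, $\varepsilon>0$). Four-point comparisons and approximate midpoints pass to such limits just as they do for sequences.

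**Lemma 4.** *Let $U$ be a nonempty open subset of any of the three spaces.*

*(a) For every $N$, $U$ contains a rescaled copy of the cube $[0,1]^N\subset\ell_p^N$.*

*(b) There is $D_U$ such that every finite subset of $Z$ embeds in $U$ with distortion at most $D_U$ and with arbitrarily small diameter.*

*Proof.* For $\mathcal M_p(Z)$, apply Lemma 1 to Dirac masses.

For $\mathcal L_p(Z)$, fix a map in $U$ and overwrite it by constants $z_1,\dots,z_N$ on $N$ disjoint sets of measure $\tau$. For small $\tau$ this embeds any given bounded subset of $Z_p^N$ in $U$, multiplying distances by $\tau^{1/p}$.

For $\mathcal P_p(Z)$, fix $\mu\in U$ supported on $m$ points. For (a), choose $N$ geodesic segments of a common length $\ell$, at distance greater than $\ell$ from each other and from $\operatorname{supp}\mu$. Use the measures $(1-\tau)\mu+\frac\tau N\sum_i\delta_{z_i}$, with $z_i$ in the $i$th segment. The obvious coupling of two such measures moves each atom to a nearest point of the target's support, so it is optimal.

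For (b), put $\mu_z=(1-\tau)\mu+\tau\delta_z$ (compare [St, Proposition 2.10]). Clearly $W_p(\mu_z,\mu_{z'})^p\le\tau d(z,z')^p$. Let $\rho$ be the shortest-path metric on $\operatorname{supp}\mu\cup\{z,z'\}$ with edge lengths $d^p$. Testing against $\rho(\cdot,z')$ gives
$$W_p(\mu_z,\mu_{z'})^p\ge\tau\rho(z,z')\ge\tau(m+1)^{1-p}d(z,z')^p.\qquad∎$$

**Part 1.** Suppose that $U$ embeds with distortion $D$ in a CBB($K$) or CAT($K$) space. By Lemma 4(a), (F2) and (F1), some norm on $\mathbb R^N$ that is $D$-equivalent to the $\ell_p$ norm embeds isometrically in a CBB(0) or CAT(0) space.

Apply the midpoint comparison to $u,-u$, their midpoint $0$, and $v$. It shows that
$$\|u+v\|^2+\|u-v\|^2-2\|u\|^2-2\|v\|^2$$
is either always nonnegative or always nonpositive. Replacing $(u,v)$ by $(u+v,u-v)$ multiplies this expression by $-2$. So it vanishes, and the norm is Euclidean. Thus $D$ is at least the Banach–Mazur distance $N^{|1/2-1/p|}$ between $\ell_p^N$ and $\ell_2^N$. Since $N$ is arbitrary, $p=2$.

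**Parts 2 and 3.** Suppose that $U$ embeds. Compose with the maps of Lemma 4(b), and rescale the target to restore the original scale of $Z$. The curvature bounds tend to 0, so (F1) gives the required embedding of $Z$.

Conversely, suppose that $Z$ embeds with distortion $D$ in a CBB(0) space $Y$. Both $\mathcal L_2(Z)$ and $\mathcal P_2(Z)$ lie isometrically in $\mathcal P_2(\mathcal L_2(Z))$. By Theorem B, every finite subset of $\mathcal X$ therefore embeds with distortion arbitrarily close to 1 in some $Z_2^N/G$. That space embeds with distortion at most $D$ in the CBB(0) space $Y_2^N/G$. Now apply (F1). For part 3, approximate by step maps and use the CAT(0) spaces $Y_2^N$.

**Part 4.** Let $f$ be an $\eta$-quasisymmetric map from $U$ to a CAT($K$) space. It is continuous. Fix distinct $a_0,a_1\in\ell_3$.

Given $\varepsilon>0$, choose a nonempty open $U'\subset U$ with $\operatorname{diam}f(U')\le\varepsilon$. Given a finite $F\subset\ell_3$ containing $a_0,a_1$, use Theorem C(1) to embed $(F,\|\cdot\|_3^\theta)$ in $U'$ with distortion at most 2. Compose with $f$, and rescale so that the images of $a_0,a_1$ are at distance 1.

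The resulting maps have the common modulus $t\mapsto\eta(2t^\theta)$ and take values in CAT($\varepsilon^2|K|$) spaces. Their ultralimit is a map from $\ell_3$ to a CAT(0) space that satisfies the same quasisymmetry inequality. It is nonconstant, so that inequality forces it to be injective. This contradicts (F3). ∎

## 4. A Poincaré inequality for Wasserstein spaces

Fix $q>p$, and let $s=q/(q-1)$. Let $V$ and $\mathsf E$ be probability spaces, thought of as vertices and edges, with measure-preserving endpoint maps $\mathsf E\ni e\mapsto e^\pm\in V$. Assume there are a linear operator $T$ and positive constants $B_\infty,B_s,\Gamma$ such that all bounded measurable $f,g:V\to\mathbb R$ satisfy
$$\operatorname{Cov}(f,g)=\mathbb E\big[Tf(e)\,(g(e^-)-g(e^+))\big],\tag{H1}$$
$$\|Tf\|_\infty\le B_\infty\|f\|_\infty,\qquad\|Tf\|_s\le B_s\|f\|_s,\tag{H2}$$
$$\mathbb E|g-\mathbb Eg|^q\le\Gamma\,\mathbb E|g(e^-)-g(e^+)|^q.\tag{H3}$$

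**Proposition 5.** *Let $Y$ be Polish of finite Nagata dimension. Every measurable map $v\mapsto\mu_v\in\mathcal P_p(Y)$ with finitely many values satisfies*
$$\mathbb E\,W_p(\mu_v,\mu_{v'})^p\le C\,(B_\infty+B_\infty\Gamma+B_s^q)\;\mathbb E\,W_p(\mu_{e^-},\mu_{e^+})^p .$$
*Here $v,v'$ are independent, and $C$ depends only on $p$, $q$ and the Nagata constants of $Y$.*

The important feature is that $B_\infty$ appears to the first power, whatever $p$ is.

*Proof.* By approximation, assume that the measures are finitely supported. Replace $Y$ by the union of their supports, which does not worsen the Nagata constants. Put
$$\bar\mu=\mathbb E\mu_v,\qquad\delta^p=\mathbb E\,W_p(\mu_v,\bar\mu)^p,\qquad\mathcal E=\mathbb E\,W_p(\mu_{e^-},\mu_{e^+})^p .$$
The left side of the proposition is at most $2^p\delta^p$, so we may assume $\delta>0$. All choices below depend on $v$ only through $\mu_v$ and are therefore measurable. Balls are closed.

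**Step 1: partitions of unity and cells.** Nothing in this step depends on $v$.

There are constants $M$ and $\gamma\ge1$ and partitions $\mathcal A_k$ of $Y$, for $k\in\mathbb Z$, with two properties. Members of $\mathcal A_k$ have diameter at most $(\gamma-1)2^k$, and each ball of radius $9\cdot2^k$ meets at most $M$ members.

Divide the functions $(1-2^{-k}d(\cdot,A))_+$, for $A\in\mathcal A_k$, by their sum, which is at least 1. This gives a partition of unity $(g_{k,A})$ with
$$\sum_A|g_{k,A}(x)-g_{k,A}(y)|\le4M2^{-k}d(x,y).\tag{1}$$
Choose points $z_A\in A$, and set $S_kf=\sum_{A\in\mathcal A_k}f(z_A)g_{k,A}$. Then $S_kf(x)$ is an average of values of $f$ on $B(x,\gamma2^k)$.

Define the level-$k$ *label* of $x$ to be
$$\{(j,A):\ k-2\le j\le k+1,\ A\in\mathcal A_j,\ d(x,A)\le2^j+2^k\}.$$
A level-$k$ *cell* is a class of points with the same level-$k$ label. Write $I_k(x)$ for the level-$k$ cell containing $x$, and $k(I)$ for the level of a cell $I$.

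A level-$k$ cell has diameter at most $(\gamma+1)2^k$. Indeed, if $x\in A\in\mathcal A_k$, then every point with the same label as $x$ is within $2^{k+1}$ of $A$.

For $j\ge k-2$ we have $2^j+2^{k+1}\le9\cdot2^j$. So the labels of all points in a ball of radius $2^k$ are subsets of one set of size at most $4M$, and the ball meets at most $2^{4M}$ level-$k$ cells. Put
$$h_I=(1-2^{-k(I)}d(\cdot,I))_+ .$$
At each point and each level, at most $2^{4M}$ of these functions are nonzero. Since $q>p$, it follows that
$$\sum_I2^{k(I)p}|h_I(x)-h_I(y)|^q\le C\sum_k2^{kp}\min\{1,2^{-k}d(x,y)\}^q\le Cd(x,y)^p.\tag{2}$$

**Step 2: a dual potential.** Fix $v$, and let $\Sigma$ be the support of an optimal coupling of $\mu_v$ and $\bar\mu$. Kantorovich duality gives functions $\varphi,\psi$ on $Y$ with $\varphi(a)-\psi(b)\le d(a,b)^p$ everywhere and equality on $\Sigma$. Consider the Hopf–Lax midpoint potential
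$$f(z)=\min_{b\in Y}\big(\psi(b)+2^{p-1}d(z,b)^p\big).$$
Since $d(a,b)^p\le2^{p-1}(d(a,z)^p+d(z,b)^p)$, we have $f(z)\ge\varphi(a)-2^{p-1}d(z,a)^p$ for every $a$. Hence, for $(a,b)\in\Sigma$ and all $z,z'$,
$$f(z)-f(z')\ge d(a,b)^p-2^{p-1}\big(d(z,a)^p+d(z',b)^p\big).\tag{3}$$

Define the positive 1-Lipschitz function
$$r(x)=r_v(x)=\delta+\min_{(a,b)\in\Sigma}\max\{d(x,a),d(x,b)\}.$$
Applying (3) with a minimizing pair gives
$$\operatorname{osc}_{B(x,R)}f\le2^p(R+r(x))^p.\tag{4}$$
For $(a,b)\in\Sigma$ we have $r(a),r(b)\le\delta+d(a,b)$. Integrating against the coupling and averaging over $v$ gives
$$\mathbb E\int r_v^p\,d\bar\mu\le2^p\delta^p.\tag{5}$$

**Step 3: smoothing at the variable scale $r$.** Put $L=48\gamma$ and
$$\beta_k=S_k\mathbf 1_{\{r\le L2^k\}},\qquad\chi_k=\beta_k-\beta_{k-1}.$$
We have $\beta_k=1$ where $r\le0.9L2^k$, and $\beta_k=0$ where $r>1.1L2^k$. It follows that $\chi_k\ge0$, that $\sum_k\chi_k=1$ with finitely many nonzero terms, and that
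$$\chi_k(x)>0\ \Longrightarrow\ 0.45L2^k<r(x)\le1.1L2^k.\tag{6}$$
Define
$$F_v=\sum_k\chi_k\,S_kf .$$
By (6), $F_v(x)$ is an average of values of $f$ on $B(x,r(x)/16)$. So (3) gives, for $(a,b)\in\Sigma$,
$$F_v(a)-F_v(b)\ge d(a,b)^p-8^{-p}(\delta+d(a,b))^p\ge\tfrac34d(a,b)^p-\tfrac14\delta^p .$$
Integrating and averaging, we obtain
$$\tfrac12\delta^p\le\mathbb E\int F_v\,d(\mu_v-\bar\mu).\tag{7}$$

**Step 4: the increments of $F_v$.** For a level-$k$ cell $I$, let $D_I=\{(x,y):x\in I,\ 0<d(x,y)\le2^k\}$. Define a function on $D_I$ by
$$H_I^v(x,y)=\chi_k(x)\,\frac{F_v(x)-F_v(y)}{2^{k(p-1)}d(x,y)} .$$
We claim:

- (i) $\|H_I^v\|_\infty\le C$.
- (ii) $H_I^v$ lies in a linear space of dimension at most $(8M)^3$ that does not depend on $v$.
- (iii) If $H_I^v\ne0$, then $r_v\ge2^k$ wherever $h_I>0$.

Suppose that $(x,y)\in D_I$ and $\chi_k(x)>0$. Then $r(x)$ and $r(y)$ lie in $(0.4L2^k,1.2L2^k)$. By (6),
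$$F_v(x)-F_v(y)=\sum_{|j-k|\le1}\big(\chi_j(x)S_jf(x)-\chi_j(y)S_jf(y)\big).\tag{8}$$

For (i), subtract a constant from $f$ so that $f(x)=0$. This does not change the increments of $F_v$. By (4), all values of $f$ used in (8) have modulus at most $C2^{kp}$. Then (1) bounds (8) by $C2^{k(p-1)}d(x,y)$.

For (ii), note that $\chi_k(x)(F_v(x)-F_v(y))$ equals $\chi_k(x)$ times the right side of (8) on all of $D_I$. This product is a homogeneous cubic polynomial in the functions $g_{j,A}(x)$ and $g_{j,A}(y)$ with $k-2\le j\le k+1$. Only its coefficients depend on $v$. These functions vanish on $D_I$ unless $(j,A)$ belongs to the label of $I$, so there are at most $8M$ variables.

For (iii), (6) gives a point $x\in I$ with $r(x)>21\gamma2^k$. The support of $h_I$ lies in $B(x,3\gamma2^k)$, and $r$ is 1-Lipschitz. This proves the claim.

For $x\ne y$ and $\ell=d(x,y)$, we can now write
$$F_v(x)-F_v(y)=R_v(x,y)+\sum_{k:\,2^k\ge\ell}2^{k(p-1)}\ell\,H^v_{I_k(x)}(x,y),\qquad|R_v(x,y)|\le C\ell^p.\tag{9}$$
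Here $R_v(x,y)=\sum_{k:\,2^k<\ell}\chi_k(x)(F_v(x)-F_v(y))$. If this term is nonzero, then $r(x)\le1.1L\ell$. In that case $F_v(x)$ and $F_v(y)$ are both averages of $f$ over $B(x,C\ell)$, and (4) gives the stated bound.

**Step 5: applying $T$.** We apply $T$ in the variable $v$. Put
$$b_I(e)=\max_{(x,y)\in D_I}\big|T[v\mapsto H_I^v(x,y)](e)\big|,$$
with $b_I=0$ if $D_I$ is empty. Expand $H_I^v$ in an Auerbach basis of the space in (ii), taken with the supremum norm, and apply (H2) to each coordinate. By (i) this gives
$$\|b_I\|_\infty\le CB_\infty,\qquad\mathbb E\,b_I^s\le CB_s^s\,\mathbb P(H_I^v\ne0).\tag{10}$$

Choose a random edge $e$. Given $e$, sample $(X,X')$ from an optimal coupling of $\mu_{e^-}$ and $\mu_{e^+}$. Put $\ell=d(X,X')$, so that $\mathbb E\ell^p=\mathcal E$.

The right side of (7) is $\sum_{x\in Y}\operatorname{Cov}(F_v(x),\mu_v(\{x\}))$. By (H1) it equals
$$\mathbb E\,T[v\mapsto F_v(X)-F_v(X')](e).$$
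So (9) and (H2) give
$$\tfrac12\delta^p\le CB_\infty\mathcal E+\mathbb E\sum_{k:\,2^k\ge\ell>0}2^{kp}\,\frac{\ell}{2^k}\,b_{I_k(X)}(e).\tag{11}$$

Put $m_I(v)=\int h_I^q\,d\mu_v$ and $\bar m_I=\mathbb E\,m_I=\int h_I^q\,d\bar\mu$. Note that $\mathbb P(X\in I\mid e)\le m_I(e^-)$. Call $v$ *heavy* for $I$ if $m_I(v)>2^q\bar m_I$, and *light* otherwise. We split the sum in (11) according to the status of $e^-$ for $I_k(X)$.

*Heavy terms.* Let $\sigma=m_I^{1/q}$. By Jensen's inequality $\mathbb E\sigma\le\bar m_I^{1/q}$, so $\sigma\le2(\sigma-\mathbb E\sigma)$ at heavy vertices. By (H3), and then Minkowski's inequality conditionally on $e$,
$$\mathbb E[m_I\mathbf 1_{\rm heavy}]\le2^q\Gamma\,\mathbb E|\sigma(e^-)-\sigma(e^+)|^q\le2^q\Gamma\,\mathbb E|h_I(X)-h_I(X')|^q .$$
Using $\ell\le2^k$, (10) and (2), the heavy terms contribute at most
$$CB_\infty\sum_I2^{k(I)p}\,\mathbb E[m_I\mathbf 1_{\rm heavy}]\le CB_\infty\Gamma\mathcal E .$$

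*Light terms.* For any $\varepsilon>0$, Young's inequality gives
$$\frac{\ell}{2^k}\,b\le\varepsilon\,(b/B_s)^s+C_\varepsilon\,(B_s\ell/2^k)^q .$$
Since $q>p$, the second summands contribute at most $CC_\varepsilon B_s^q\mathcal E$ in total. By lightness and (10), the first summands contribute at most
$$C\varepsilon\sum_I2^{k(I)p}\,\bar m_I\,\mathbb P(H_I^v\ne0)\ \le\ C\varepsilon\,\mathbb E\int\sum_{k:\,2^k\le r_v(x)}2^{kp}\,d\bar\mu(x)\ \le\ C\varepsilon\delta^p .$$
The first inequality uses (iii) and the bounded overlap of the $h_I$ at each level. The second uses (5).

Choose $\varepsilon$ so that $C\varepsilon\le1/4$, and absorb this term into the left side of (11). We get $\delta^p\le C(B_\infty+B_\infty\Gamma+B_s^q)\mathcal E$. ∎

To verify the hypotheses we use a standard estimate.

**Lemma 6.** *Let $Pg(v)=\mathbb E[g(e^+)\mid e^-=v]$ and $\Pi g=\mathbb Eg$. Suppose that $\|P-\Pi\|_{2\to2}\le\lambda<1$. Then $\mathcal G=\sum_{j\ge0}(P^j-\Pi)$ has norm at most $C(t,\lambda)$ on $L_t$ for $1<t<\infty$. Moreover, (H3) holds with $\Gamma=C(q,\lambda)^q$.*

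*Proof.* The operator $P^j-\Pi$ has norm at most 2 on $L_1$ and $L_\infty$, and at most $\lambda^j$ on $L_2$. By Riesz–Thorin interpolation its $L_t$ norm decays geometrically. Finally, $g-\mathbb Eg=\mathcal G(g-Pg)$, and Jensen's inequality gives $\|g-Pg\|_q^q\le\mathbb E|g(e^-)-g(e^+)|^q$. ∎

## 5. Expanders: Theorems C(2), C(3) and D(2)

The graph $V_n$ has diameter $O(\log n)$. Since its degree is fixed, at least half of all pairs of vertices are at distance $\gtrsim\log n$.

**Proof of C(3).** Let $\mathsf E$ be the set of directed edges with uniform measure, let $q=p+1$, and put $Tf(e)=\mathcal Gf(e^-)$. Since $P$ is self-adjoint,
$$\mathbb E\big[Tf(e)(g(e^-)-g(e^+))\big]=\langle\mathcal Gf,g-Pg\rangle=\langle f-\Pi f,g\rangle,$$
which is (H1). Lemma 6 gives $B_s,\Gamma=O(1)$. Also $\|P^j-\Pi\|_{\infty\to\infty}\le\min\{2,\sqrt n\,\lambda^j\}$, so $B_\infty=O(\log n)$. Proposition 5 now gives
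$$\mathbb E\,W_p(\mu_v,\mu_{v'})^p\lesssim\log n\cdot\mathbb E\,W_p(\mu_{e^-},\mu_{e^+})^p .$$
If $v\mapsto\mu_v$ embeds $(V_n,d_n^\alpha)$ with distortion $D$, this yields $(\log n)^{\alpha p}\lesssim D^p\log n$, as claimed.

For sharpness, the identity map from $(V_n,d_n^\alpha)$ to $(V_n,d_n^{1/p})$ has distortion $O((\log n)^{\alpha-1/p})$. By [ANN, Theorem 1], the latter space embeds in $\mathcal P_p(\mathbb R^3)$ with distortion less than 2. After approximation and rescaling, the measures are supported in $[0,1]^3$. Push them forward to $Y$. ∎

**Proof of C(2).** The upper bound follows in the same way from C(1).

For the lower bound we use Markov type, as in [ANN, Z1]. For every stationary reversible finite Markov chain $(v_t)$ and every real function $f$ on its states,
$$\mathbb E\,d(f(v_t),f(v_0))^p\le C_p\,t^{p\theta}\,\mathbb E\,d(f(v_1),f(v_0))^p.\tag{12}$$
This is due to [Ba] for $p\le2$ and [NPSS] for $p>2$. By integration, (12) holds for maps into $L_p$. Zolotov [Z1, Theorem 1] shows that such an inequality passes from a space to its $p$-Wasserstein space with the same constant.

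By assumption, $\mathcal L_p(Z)$ embeds bi-Lipschitzly in $L_p$. So Theorem B gives (12) for maps into $\mathcal M_p(Z)$, with a constant that also depends on $Z$.

For the random walk on $V_n$ and a suitable $t=O(\log n)$, all $t$-step transition probabilities are at least $1/(2n)$. Hence an embedding of distortion $D$ satisfies $(\log n)^{\alpha p}\lesssim D^p(\log n)^{p\theta}$. ∎

**Proof of D(2).** Every $f:V_n\to L_p$ satisfies $\mathbb E\|f(v)-f(v')\|^p\lesssim\mathbb E\|f(e^-)-f(e^+)\|^p$ [Ma]. Hence $c_{\mathcal L_p(Z)}(V_n,d_n^\theta)\to\infty$, whereas $c_U(V_n,d_n^\theta)=1$. A Lipschitz section of the 1-Lipschitz map $Q$ would be a bi-Lipschitz embedding. ∎

## 6. Flat tori: Theorem D(1)

We use flat tori of the kind that Khot and Naor [KN] used to obstruct Hilbert embeddings. By the Minkowski–Hlawka theorem, there is a lattice $\Lambda\subset\mathbb R^n$ of covolume 1 whose dual $\Lambda^*$ has no nonzero vector shorter than $c\sqrt n$, where $c>0$ is universal. Take $n$ large, and put
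$$\mathbb T=\mathbb R^n/\Lambda,\qquad R=\operatorname{diam}\mathbb T,\qquad m=\lfloor c\sqrt n\rfloor .$$
A Euclidean ball of radius $R$ has volume at least 1, so $R\gtrsim\sqrt n$. By homogeneity and the triangle inequality, two independent uniform points of $\mathbb T$ have mean distance at least $R/2$. Let $F_n$ be a finite $(R/m)$-dense subset of $\mathbb T$.

**The set $F_n$ embeds in $U$ with distortion at most 2.** After an arbitrarily small linear perturbation, used only in this paragraph, $\Lambda$ contains $k\mathbb Z^n$ for some integer $k\ge1$. Then $\mathbb T$ is a quotient of $(\mathbb R/k\mathbb Z)^n$ by a finite group of translations. The torus $(\mathbb R/k\mathbb Z)^n$ embeds in $\mathbb R^{2n}$ with distortion $\pi/2<2$. Apply Lemma 2 and Corollary 3.

**The distortion of $F_n$ in $\mathcal P_{p'}(Y)$ tends to infinity.** Since $p'>1$, we can choose $q\ge2$ with $p'<q<p'+1$.

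Let $\xi$ be the sum of a uniform point of the Voronoi cell of $\Lambda$ and an independent standard Gaussian vector. Then $\xi$ is uniform modulo $\Lambda$, and $\mathbb E|\xi|^{p'}\lesssim R^{p'}$. The Gaussian part gives
$$\big|\mathbb E\,e^{2\pi ij\langle w,\xi\rangle/m}\big|\le e^{-j^2}\qquad(j\in\mathbb Z,\ w\in\Lambda^*\setminus\{0\}).\tag{13}$$

Take $V=\mathbb T$. An edge is a pair $e=(v,\xi)$, with $v$ uniform and independent of $\xi$. Its endpoints are $e^-=v$ and $e^+=v+\xi/m$. By (13) and Lemma 6, $\Gamma=O(1)$. Define
$$Tf(v,\xi)=\sum_{j=0}^{m-1}(f-\mathbb Ef)(v-j\xi/m).$$
Translating $v$ in each summand and telescoping, the right side of (H1) becomes
$$\mathbb E\big[(f(v)-\mathbb Ef)(g(v)-g(v+\xi))\big].$$
This equals $\operatorname{Cov}(f,g)$, because $v+\xi$ is independent of $v$.

The operator $T$ has norm at most $2m$ on $L_1$ and on $L_\infty$. Parseval's identity and (13) give
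$$\|Tf\|_2^2\le\|f\|_2^2\sum_{j,j'=0}^{m-1}e^{-(j-j')^2}\le2m\|f\|_2^2 .$$
Since $1<s\le2$, interpolation lets us take $B_s=(2m)^{1/s}$. Thus $B_\infty+B_\infty\Gamma+B_s^q\lesssim m^{q-1}$.

Suppose that $F_n$ embeds in $\mathcal P_{p'}(Y)$ with distortion $D$. Precompose the embedding with a measurable nearest-point map $\mathbb T\to F_n$, which changes distances by at most $2R/m$. Proposition 5, with exponent $p'$, gives
$$R^{p'}\lesssim m^{q-1}D^{p'}(R/m)^{p'} .$$
Hence $D^{p'}\gtrsim m^{p'+1-q}\to\infty$. The images of the sets $F_n$ in $U$ prove Theorem D(1). ∎

The same sets show that finite subsets of $\mathcal P_2(\ell_2)$ do not embed with bounded distortion in $\mathcal P_2(\mathbb R^d)$ for any fixed $d$.
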